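\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,mathtools,enumerate}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\dd}{\mathrm d}
\newcommand{\eps}{\varepsilon}
\newcommand{\cE}{\mathcal E}
\newcommand{\cX}{\mathcal X}
\newcommand{\sE}{\mathsf E}
\newcommand{\sA}{\mathsf A}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\ReTr}{ReTr}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\cost}{cost}

\title[Roughening of the confining string]{Anisotropic lattice Yang--Mills:\\ roughening of the confining string}
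\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The confining string of a lattice Yang--Mills model is expected to undergo a roughening transition, beyond which it behaves like the string of the continuum theory. We prove that such a transition occurs for $\SU(N)$ with the Wilson action, for every $N\ge2$ and in every dimension $n\ge3$. The plaquettes containing one distinguished direction have inverse coupling $\beta$, and the others have a small inverse coupling. For small $\beta$, the flux sheet spanning an $R\times R$ loop has bounded width. For large $\beta$, its width is of order $\sqrt{\log R}$, as predicted by L\"uscher, M\"unster and Weisz. We then show that, for large $\beta$, the force between static quarks exceeds the string tension by at least $c/R^2$, which is the sign and order of L\"uscher's term. The main step is a stability theorem for a Kosterlitz--Thouless phase, which does not require the weights of the flux surfaces to be positive.
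\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and main result}

Fix $N\ge2$ and $n\ge3$. A gauge field on a rectangular box in $\Z^n$ assigns a matrix $Q_e\in\SU(N)$ to every oriented edge, and reversing the edge inverts the matrix. Let $Q_p$ and $Q_\gamma$ be the ordered products around a plaquette $p$ and a loop $\gamma$, and put $W_\gamma=\Tr Q_\gamma$. The Wilson measure with free boundary conditions has density proportional to
\begin{equation}\label{eq:measure}
 \exp\Big(N\sum_p\beta_p\ReTr Q_p\Big)
\end{equation}
with respect to product Haar measure. We call the $n$th coordinate the \emph{height}. Edges and plaquettes are \emph{vertical} if they contain the $n$th direction, and \emph{horizontal} otherwise. We take
\[
 \beta_p=\beta\quad(p\text{ vertical}),\qquad \beta_p=b\quad(p\text{ horizontal}).
\]
This is the usual anisotropic lattice \cite{Kar82}. For any $\beta$, and $b$ small depending on $\beta$, a cluster expansion gives an infinite volume limit $\langle\cdot\rangle$ with a mass gap. That part is standard and is recalled in Section~\ref{sec:setup}. Our results concern the string.

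Let $\gamma$ be the boundary of the rectangle $[0,R]\times[0,T]$ in the $12$-plane through the origin, and write $W(R,T)=\langle W_\gamma\rangle$. We will see that $W(R,T)>0$. For $T=R$, let $x_0$ be the unit square with lower left corner $(\lfloor R/2\rfloor,\lfloor R/2\rfloor)$. As in \cite{LMW81}, the \emph{profile} of the flux sheet is the excess action density
\[
 \rho_R(t)=\sum_p\bigg(\frac{\langle W_\gamma\ReTr Q_p\rangle}{\langle W_\gamma\rangle}-\langle\ReTr Q_p\rangle\bigg),
 \qquad \widehat\rho_R(\lambda)=\sum_{t\in\Z}e^{i\lambda t}\rho_R(t).
\]
Here $p$ runs over the $12$-plaquettes at height $t$ that project onto $x_0$. For $n=3$ there is only one.

\begin{theorem}\label{theo:main}
Let $n\ge3$ and $N\ge2$. There are $0<\beta_-<\beta_+<\infty$ and a positive function $b_*$ on $(0,\infty)$, bounded away from zero on compact sets, with the following property. If $0<b\le b_*(\beta)$, there are $c,C>0$ such that for all $R\ge2$ and $|\lambda|\le\pi$,
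\begin{align}
 c&\le\widehat\rho_R(\lambda)\le C &&\text{if }\beta\le\beta_-,\label{eq:rigid}\\
 cR^{-C\lambda^2}&\le\widehat\rho_R(\lambda)\le CR^{-c\lambda^2}&&\text{if }\beta\ge\beta_+.\label{eq:rough}
\end{align}
In particular, the width $\sum_t\rho_R(t)/\max_t|\rho_R(t)|$ is bounded in the first case, and lies between two positive multiples of $\sqrt{\log R}$ in the second.
\end{theorem}

Theorem~\ref{theo:main} is proved at the end of Section~\ref{sec:counting}. One value of $b$ serves for all $\beta\in[\beta_-,\beta_+]$. Along this segment the string passes from rigid to rough while the bulk stays massive. Rigidity at strong coupling is a familiar phenomenon \cite{Dob72,Bor84}, and the substance of the theorem is the upper bound in \eqref{eq:rough}. The transition and the logarithmic law were predicted in \cite{IPZ80,HHH81,LMW81}.

Next we show that the rough phase is visible in the Wilson loop expectations themselves. The static potential and the string tension are
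\[
 V(R)=-\lim_{T\to\infty}T^{-1}\log W(R,T),\qquad \sigma=\lim_{R\to\infty}\big(V(R+1)-V(R)\big).
\]
Reflection positivity makes $\log W$ convex in each variable, so both limits exist and $V$ is concave \cite{Sei78,Bac86}.

\begin{theorem}\label{theo:luscher}
Let $\beta\ge\beta_+$ and $0<b\le b_*(\beta)$. Then $\sigma>0$, and there is $c>0$ such that
\begin{equation}\label{eq:luscher}
 V(R+1)-V(R)\ge\sigma+\frac c{R^2}\qquad\text{for all }R\ge1 .
\end{equation}
\end{theorem}

Theorem~\ref{theo:luscher} is proved in Section~\ref{sec:potential}. For a rough string, $V(R)$ is predicted to contain a negative multiple of $1/R$, known as the L\"uscher term \cite{LSW80,Lus81}. The bound \eqref{eq:luscher} has the corresponding sign and order.

The proofs start from an expansion of $\langle W_\gamma\rangle$ in surfaces. To leading order in $b$ this is the solid-on-solid model, which is rough at high temperature \cite{FS81,OtS25}. The corrections need not be positive, and they are not uniformly small on steep surfaces. We therefore take the Fourier transform in the heights. The result is a positive measure: a planar rotator model at low temperature with a small perturbation of arbitrary sign. We show that it keeps a positive stiffness at all scales. For this we integrate out its non-convex defects one scale at a time, in a way that preserves uniform convexity.

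Several ingredients are borrowed. The decomposition of surfaces follows Dobrushin \cite{Dob72}. The hierarchy of neutral clusters and its counting are adapted from Fr\"ohlich and Spencer \cite{FS81}, with a removal rule like that of \cite{BH13}. Gaussian mixtures were used for gradient fields in \cite{BS11,AHPS21}, and convexity was recovered by partial integration in \cite{CDM09}. We mark small interactions as in \cite{She26}. We also use the Helffer--Sj\"ostrand formula \cite{HS94,NS97} and hole filling \cite{Wid71}. Some comments on the scope of the results follow.
\begin{enumerate}
\item Shen \cite{She26} proved a mass gap when the unrestricted couplings lie in disjoint coordinate planes, and asked about the 3D model with only one small coupling. For $n=3$ our model is of this type. Our threshold $b_*$ depends on $\beta$, so we do not obtain the uniformity of his theorem.
\item We do not treat the isotropic model. We also do not determine the coefficient of the L\"uscher term, or prove an upper bound matching \eqref{eq:luscher}. For $n\ge4$ we prove roughness in one of the $n-2$ transverse directions.
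\item The stability theorem, Proposition~\ref{prop:stiff}, does not refer to gauge theory. Its proof uses no ferromagnetic correlation inequality, reflection positivity or translation invariance.
\end{enumerate}

Delocalization is known for many integer-valued height functions, see \cite{FS81,Lam22,AHPS21,BPR24,OtS25,DEG26}, and for tilted interfaces of the low temperature 3D Ising model \cite{LL26}. All these works concern surfaces with positive weights. We know of no earlier proof of a roughening transition, or of a bound such as \eqref{eq:luscher}, for $\SU(N)$ lattice gauge theory.

\section{Setup for proof}\label{sec:setup}

In this section constants may depend on $n,N$ and, locally uniformly, on $\beta$. They do not depend on $b$ or $\gamma$.

Normalize each plaquette weight to have Haar integral one, and write it as $1+g_p(Q_p)$. Expanding the exponential shows that $g_p$ is a sum of nontrivial characters with nonnegative coefficients. Denote the coefficient of $\overline{\Tr}$ by $Nu$ for vertical $p$ and by $Nz$ for horizontal $p$. Then $0<u<1$, with $u\to0$ as $\beta\to0$ and $u\to1$ as $\beta\to\infty$. The function $z(b)$ is analytic with a simple zero at $0$. For vertical $p$, convolution with $g=g_p$ is a strict contraction of $L^2$, so
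\[
 \|g^{*m}\|_\infty\le Ce^{-8\kappa m}\qquad\text{for some }\kappa\in(0,1].
\]

A function $F$ has \emph{charge} $a\in\Z/N\Z$ if $F(e^{2\pi i/N}Q)=e^{2\pi ia/N}F(Q)$. For horizontal $p$, split $g_p$ into $N+1$ pieces: the \emph{basic} piece $Nz\overline{\Tr}$, of charge $-1$, and the charge components of the remainder. Every piece is $O(b)$, and the non-basic piece of charge $-1$ is $O(b^2)$.

A \emph{surface} $S$ is a finite set of plaquettes, with a choice of piece for each of its $\nu(S)$ horizontal plaquettes. Let $w(S)$ be the Haar integral of the product of the corresponding functions. Let $w_\gamma(S)$ be the same integral with the extra factor $W_\gamma$. Both are real, by the symmetry $Q\mapsto\overline Q$. By gauge invariance we may set the vertical edge variables to the identity. The integrals then factorize over components, where plaquettes are adjacent if they share a \emph{horizontal} edge. A surface of nonzero weight obeys two rules.
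\begin{itemize}
\item[(R1)] No horizontal edge is used exactly once by the plaquettes and $\gamma$ together.
\item[(R2)] If multiplying some edge variables by $e^{2\pi i/N}$ multiplies the integrand by a constant, then that constant is $1$.
\end{itemize}

We need one counting estimate. Fix $\nu_0\ge1$ horizontal \emph{root} edges. A \emph{node} is a root or an edge of a horizontal plaquette of $S$. Consider the surfaces with $\nu(S)=\nu$ in which each component contains a root, and the vertical plaquettes form strips between consecutive nodes. Integrating the inner edges of a strip of length $m$ gives $g^{*m}$. Explore $S$ from the roots. At each of the at most $4\nu+\nu_0$ nodes, record the incident horizontal plaquettes, their pieces, and the lengths of the strips above and below. This gives
\begin{equation}\label{eq:count}
 \sum_S e^{4\kappa|S|}\prod_{\text{strips}}\|g^{*m}\|_\infty\le C^{\nu+\nu_0}.
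\end{equation}

Recall the theorem of Koteck\'y and Preiss \cite{KP86}, \cite[Chapter~5]{FV17}. Suppose that a polymer gas with complex activities $w$ admits functions $a,d\ge0$ with $\sum_{S'\nsim S}|w(S')|e^{a(S')+d(S')}\le a(S)$ for all $S$, where $\nsim$ denotes incompatibility. Then the partition function is the exponential of the sum of the cluster weights. Moreover, the absolute weights of the clusters incompatible with $S$, each multiplied by $e^{\sum d}$, add up to at most $a(S)$.

By (R1) and \eqref{eq:count}, for small $b$ this applies to connected surfaces, with $a=\kappa|S|$ and $d=\kappa|S|+\frac12\nu(S)\log(1/b)$. Let $\Phi(D)$ be the total weight of the clusters whose union is the plaquette set $D$. Since $\nu(D)\ge1$, for each horizontal edge $e$ we have
\begin{equation}\label{eq:vacuum}
 \sum_{D\ni e}|\Phi(D)|e^{\kappa|D|}b^{-\nu(D)/4}\le b^{1/4}.
\end{equation}
The infinite volume limit and the exponential decay of plaquette correlations follow as in \cite{OS78}. For the Wilson loop we obtain the absolutely convergent series
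\begin{equation}\label{eq:surfaces}
 \langle W_\gamma\rangle=\sum_I w_\gamma(I)\,e^{-\sum_{D\nsim I}\Phi(D)}
 =\sum_I\sum_{\mathcal F}w_\gamma(I)\prod_{D\in\mathcal F}\big(e^{-\Phi(D)}-1\big).
\end{equation}
Here $I$ runs over the surfaces all of whose components contain an edge of $\gamma$. The sum over $\mathcal F$ is over finite families of sets $D$ that share a horizontal edge with $I$.

We now assign heights. Project $\Z^n$ onto the $12$-plane and call the unit squares of that plane \emph{faces}. Let $\Lambda$, $\sE$ and $\mathsf V$ be the faces, edges and vertices of the closed rectangle bounded by $\gamma$. For each slab $\{j\le x_1\le j+1\}$ crossed by $\gamma$, take the plaquettes of $I$ that cross it, and join those that share an edge in direction $1$. The components containing an edge of $\gamma$ form the \emph{string} of the slab.

Let $x\in\Lambda$ be a face in this slab. Apply (R2) to the direction $1$ edges of the string on one side of $x$. It shows that the $12$-plaquettes of the string over $x$ have total charge $-1$, so there is at least one. Choose one uniformly, independently for each $x$, and let $h_x$ be its height. Put $h=0$ off $\Lambda$. For a bounded function $O(h)$, let $[O]_\gamma$ be the series \eqref{eq:surfaces} with the average of $O$ over these choices inserted.

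Finally we define the rotator model. A \emph{form} is a vector $k\in\R^{\sE}$. It has Euclidean norm $|k|$ and circulation $\curl k\in\R^\Lambda$ around the faces. A \emph{$\delta$-perturbation} is a family $(U_Y)$ indexed by the connected sets $Y\subset\Lambda$. Each $U_Y$ is a real, even, $2\pi$-periodic $C^2$ function of the values of $k$ on the sides of the faces of $Y$, and
\[
 |\partial_A^iU_Y|\le\delta^{|Y|}\max_{e\subset Y}|A_e|^i\qquad(i=0,1,2)
\]
for all forms $A$. For $\eps>0$ put $w_\eps(t)=\sum_{m\in\Z}e^{-\eps|m|+imt}>0$. Given $f\in\R^\Lambda$, take any $A$ with $\curl A=f$ and set
\begin{equation}\label{eq:Z}
 Z(f)=\int_{[0,2\pi]^{\mathsf V}}\prod_{e\in\sE}w_\eps(k_e)\,e^{\sum_YU_Y(k)}\Big|_{k=A+\nabla\theta}\ \prod_{y\in\mathsf V}\frac{\dd\theta_y}{2\pi}.
\end{equation}

\begin{proposition}\label{prop:dual}
Fix $\beta,\delta>0$ and let $\eps=-\log u$. If $b>0$ is small enough, then every rectangle has a $\delta$-perturbation such that
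\begin{equation}\label{eq:dual}
 \big[e^{i\langle f,h\rangle}\big]_\gamma=Nz^{|\Lambda|}Z(f)\qquad(f\in\R^\Lambda).
\end{equation}
Moreover, for $T=R$ and all real $\lambda$,
\begin{equation}\label{eq:profile}
 \frac12\,\frac{Z(\lambda1_{x_0})}{Z(0)}\le Nb\,\widehat\rho_R(\lambda)\le2\,\frac{Z(\lambda1_{x_0})}{Z(0)}.
\end{equation}
\end{proposition}

\begin{proof}
\textbf{Step 1.} Consider a nonzero term of \eqref{eq:surfaces}. The \emph{column} of a face $x$ consists of the horizontal plaquettes whose minimal vertex projects to the lower left corner of $x$. A face outside $\Lambda$ is \emph{regular} if its column does not meet $I$. A face in $\Lambda$ is \emph{regular} if its column meets $I$ in a single $12$-plaquette carrying the basic piece; we call this plaquette regular too.

Take the irregular faces and the faces whose columns meet some $D\in\mathcal F$. Add all faces sharing a vertex with one of them. The components $X$ of this set, with faces adjacent when they share a side, are the \emph{polymers}. Let $E(X)$ be the set of edges having both faces in $X$, and let $\sE_0$ consist of the edges of $\sE$ in no $E(X)$. The sets $E(X)$ are pairwise vertex-disjoint, and each $D\in\mathcal F$ lies over a single polymer.

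Let $m_e$ be the value of $h$ on the left of $e$ minus its value on the right. By (R1), over $e\in\sE_0$ the surface consists of a strip of length $|m_e|$. The strip joins the two adjacent regular plaquettes, or one such plaquette to $\gamma$. Let $I_X$ consist of the plaquettes of $I$ in the columns of $X$, and the vertical plaquettes of $I$ over the edges and vertices of $E(X)$. Only the regular plaquettes of $I_X$ can be adjacent to $I\setminus I_X$.

\smallskip
\textbf{Step 2.} We claim that $I_X$ is connected, if the edges of $\gamma$ in $E(X)$ are regarded as joined to each other. Let $I'$ be a component. Let $c(x)$ be the total charge of its $12$-plaquettes over $x$, increased by $1_{x\in\Lambda}$ if $I'$ contains those edges of $\gamma$. Applying (R2) to the edges of $I'$ over an edge of $E(X)$ shows that $c$ is constant on $X$.

By the definition of $I$, the component $I'$ contains a regular plaquette or those edges of $\gamma$. If $X\subset\Lambda$, this forces $c=-1$, so $I'$ contains every regular plaquette over $X$. Otherwise $X$ has a regular face outside $\Lambda$, since $X$ is finite and contains all neighbours of its irregular faces. Then $c=0$, which forces $I'$ to contain the edges of $\gamma$. In both cases $I'$ is the only component.

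\smallskip
\textbf{Step 3.} The \emph{shape} of $X$ consists of $I_X$, the sets $D$ over $X$, the edges of $\gamma$ in $E(X)$, and the plaquettes chosen to define $h$ on $X$. It is taken modulo translations in directions $3,\dots,n$, and it determines $m$ on $E(X)$. It also determines the probability of the choices. Indeed, every regular plaquette is on a string. So a plaquette of $I_X$ is on a string exactly when it is joined, within $I_X$ and its slab, to a regular plaquette or to $\gamma$.

Conversely, take disjoint non-adjacent polymers with connected shapes, and integers $m_e$ for $e\in\sE_0$. They come from exactly one term, provided that the whole of $m$ is the difference field of some $h$. To see this, place each shape at the position prescribed by $h$. The resulting surface is connected to $\gamma$ because the shapes are connected. For $n\ge4$, the coordinates $3,\dots,n-1$ impose no further condition. Their differences vanish except on sides of irregular faces, and the four faces at an endpoint of such a side lie in one polymer.

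The weight factorizes too. Write $W_\gamma$ and the traces of the regular plaquettes as sums over one matrix index at each corner. For $e\in\sE_0$, Schur orthogonality gives
\[
 \iint Q_{ij}\,g^{*m}(Q^{-1}Q')\,\overline{Q'_{i'j'}}\,\dd Q\,\dd Q'=N^{-1}u^m\delta_{ii'}\delta_{jj'},\qquad m=|m_e|,
\]
with the same result when there is no strip. This identifies indices only over the same vertex of $\mathsf V$. A vertex on no $E(X)$ thus contributes a factor $N$. Every remaining index and edge variable belongs to a single polymer. Since $|\mathsf V|-|\sE|+|\Lambda|=1$, we get
\begin{equation}\label{eq:sos}
 [O]_\gamma=Nz^{|\Lambda|}\sum_hO(h)\sum_{\{X\}}\prod_{e\in\sE_0}u^{|m_e|}\prod_XK_X(m).
\end{equation}
Here $K_X(m)$ is the sum of the weights of the shapes with the given values of $m$ on $E(X)$, divided by $z^{|X\cap\Lambda|}$ and by a factor $N^{O(|X|)}$. It is real, and it is even by reflection of the height.

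\smallskip
\textbf{Step 4.} Count a non-basic piece of charge $-1$ twice, and every other piece once. Each face of $X\cap\Lambda$ then carries at least one power of $b$, and each irregular face carries at least one more. Write the total as $|X\cap\Lambda|+\nu'$. Then
\[
 \nu(I_X)\le|X|+\nu',\qquad |X|\le9\Big(\nu'+\sum_D\nu(D)\Big).
\]
The normalized weight of a shape is at most
\[
 C^{|X|}(Cb)^{\nu'}\prod_{\text{strips}}\|g^{*m}\|_\infty\prod_D2|\Phi(D)|
\]
times the probability of the choices. Extract the factor $b^{(\nu'+\sum\nu(D))/4}\le b^{|X|/36}$. By \eqref{eq:vacuum}, the sum over the sets $D$ is then at most $e^{\kappa|I_X|}$. By Step 2 we can sum over $I_X$ with \eqref{eq:count}, taking as roots the edges of $\gamma$ in $E(X)$, or else an edge of one regular plaquette. Step 2 also gives $|m_e|\le|I_X|$. Therefore
\begin{equation}\label{eq:K}
 \sum_m|K_X(m)|\Big(1+\sum_{e\in E(X)}|m_e|\Big)^2\le(Cb^{1/36})^{|X|}.
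\end{equation}

\smallskip
\textbf{Step 5.} We have $\langle f,h\rangle=\langle A,m\rangle$. An integer form $m$ is a difference field exactly when it is orthogonal to all gradients, and we impose this by averaging $e^{i\langle\nabla\theta,m\rangle}$ over $\theta$. Then \eqref{eq:sos} becomes \eqref{eq:dual}, with $e^{\sum U_Y}$ replaced by the polymer partition function
\[
 \Xi(k)=\sum_{\{X\}}\prod_X\zeta_X(k),\qquad
 \zeta_X(k)=\frac{\sum_mK_X(m)e^{i\langle k,m\rangle}}{\prod_{e\in E(X)\cap\sE}w_\eps(k_e)}.
\]
The activities are real and even. By \eqref{eq:K}, they and their first two derivatives are bounded by $(Cb^{1/36})^{|X|}$. The cluster expansion of $\log\Xi$ therefore converges in the Banach algebra $C^2$. Let $U_Y$ be the sum of the clusters whose union has image $Y$ under the nearest point projection onto $\Lambda$. This is a $\delta$-perturbation for small $b$.

\smallskip
\textbf{Step 6.} Let $p$ run over the $12$-plaquettes above $x_0$, with heights $t(p)$. Then
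\[
 Nb\,\widehat\rho_R(\lambda)\langle W_\gamma\rangle=\sum_pe^{i\lambda t(p)}\,b\,\partial_{\beta_p}\langle W_\gamma\rangle .
\]
Differentiate \eqref{eq:surfaces} termwise and extract $e^{i\lambda h_{x_0}}$. If $x_0$ is in no polymer, the term is multiplied by $\chi=bz'/z=1+O(b)$. Otherwise only the polymer containing $x_0$ changes. Its new activity $\zeta'_X$ is again real, by reflection. It obeys the same bound as $\zeta_X$ by Cauchy's estimate, since our bounds hold for complex $|\beta_p-b|\le b/2$ and have room for the sum over $p$. Hence $\Xi$ is replaced by
\[
 \chi\,\Xi+\sum_{X\ni x_0}(\zeta'_X-\chi\zeta_X)\,\Xi^X ,
\]
where $\Xi^X$ allows only polymers compatible with $X$. Since $|\Xi^X|\le C^{|X|}\Xi$, this lies between $\Xi/2$ and $2\Xi$ for small $b$. This proves \eqref{eq:profile}.
\end{proof}

The logarithm of the integrand in \eqref{eq:Z} is even, and its second derivative in a direction $A$ is at most $C|A|^2$ in modulus. Jensen's inequality therefore gives
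\begin{equation}\label{eq:jensen}
 Z(f)\ge e^{-C|A|^2}Z(0)\qquad\text{whenever }\curl A=f .
\end{equation}
The next three sections prove a bound in the other direction.

\section{Gaussian decomposition and clusters}\label{sec:clusters}

Write $B(x,t)$ for the part of the rectangle within $\ell^\infty$ distance $t$ of the centre of the face $x$. It is \emph{interior} if it does not meet the boundary of the rectangle.

\begin{proposition}\label{prop:stiff}
There are absolute constants $\eps_0,\delta,c,C>0$ such that the following holds for $\eps\le\eps_0$, every rectangle and every $\delta$-perturbation. Let $r\ge r_0(\eps)$ and $100r\le r'\le r^2$. Let $B(y_i,r')$, $1\le i\le\nu$, be disjoint and interior, and let $f_i$ be a probability vector supported in $B(y_i,r)$. Assume either that $\nu=1$ and $f_1=1_{y_1}$, or that $\max f_i\le1/r$ for all $i$. Then, for $f=\sum_i\lambda_if_i$ with $|\lambda_i|\le\pi$,
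\begin{equation}\label{eq:stiff}
 Z(f)\le Ce^{\nu+|\Lambda|r^{-10}}\,Z(0)\prod_{i=1}^\nu(r'/r)^{-c\lambda_i^2}.
\end{equation}
\end{proposition}

We refer to the two cases as a \emph{point source} and a \emph{spread source}. In the proof, $c$ and $C$ are absolute constants. We choose a large integer $\ell$, then $\eps_0$ and $\delta$ small depending on $\ell$, and finally $r_0$.

Poisson summation gives
\[
 w_\eps(k)=\sum_{j\in\Z}\frac{2\eps}{\eps^2+(k+2\pi j)^2}=\frac1\eps\int_0^\infty e^{-s/2}\,\vartheta_{s/\eps^2}(k)\,\dd s,
 \qquad\vartheta_t(k)=\sum_{j\in\Z}e^{-t(k+2\pi j)^2/2}.
\]
For $t\le2$ we have $\vartheta_t\ge c$ and $\|\vartheta_t\|_{C^2}\le Ct^{-1/2}$. So the integral over $(0,\eps^2)$ is $\psi(k)$ times the integral over $(\eps^2,2\eps^2)$, where $\psi\ge0$ is even and periodic and $\|\psi\|_{C^2}\le C$. Next write
\[
 e^{U_Y+2\delta^{|Y|}}=1+M_Y,\qquad \delta^{|Y|}\le M_Y\le4\delta^{|Y|}.
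\]
Expand the product over $Y$ as a sum over families $\mathcal M$ of \emph{marks}. Unfold the periodic sums into a sum over \emph{vortex} configurations $q\in\Z^\Lambda$. Up to a factor independent of $f$, this gives
\begin{equation}\label{eq:mixture}
 Z(f)=\sum_{\mathcal M,q}\int_{[\eps^2,\infty)^{\sE}}\prod_ee^{-s_e/2}\dd s_e\int_{\curl k=f+2\pi q}e^{-\cE(k)/2}M(k)\,\dd k ,
\end{equation}
where $\dd k$ is Lebesgue measure on the affine space and
\[
 \cE(k)=\eps^{-2}\sum_es_ek_e^2,\qquad M(k)=\prod_{Y\in\mathcal M}M_Y(k)\prod_{e:\,s_e\le2\eps^2}\big(1+\psi(k_e)\big).
\]
A subscript on $\cE$ restricts the sum. We call $(s,\mathcal M,q)$ a \emph{datum}. The logarithm of each factor of $M$ has oscillation and first two derivatives bounded by $C$.

Cut $\Lambda$ by grid lines into rectangular \emph{blocks} with sides in $[\ell,2\ell]$, and assign each edge to the block of one of its faces. An edge is \emph{weak} if $s_e<c_0$, \emph{strong} if $s_e\ge c_0$, and \emph{tiny} if $s_e\le\eps$. A block is \emph{elliptic} if
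\begin{itemize}
\item each self-avoiding path of faces with $\ell$ steps crosses at most $\ell/8$ of its weak edges, and
\item the sum of $s_e$ over its edges is at most $C_0\ell^2$.
\end{itemize}
The absolute constants $c_0\le1$ and $C_0\ge16$ are fixed in Lemma~\ref{lem:conductances}.

\begin{lemma}\label{lem:annulus}
Let $100\ell\le t\le\min(R,T)/10$, and suppose that $\sA=B(x,2t)\setminus B(x,t)$ meets only elliptic blocks.
\begin{enumerate}[\upshape(a)]
\item Suppose that $B(x,2t)$ is interior, and that a form $A$ has circulation of modulus at least $\lambda$ along every circuit in $\sA$ surrounding $x$. Then $\cE_{\sA}(A)\ge c\eps^{-2}\lambda^2$.
\item Let $\xi$ map the vertices to a Hilbert space, and let $|\cdot|_*$ be a seminorm on the span of its values. Put $\mathfrak e_U(\xi)=\cE_U(\nabla\xi)+\sum_{y\in U}|\xi_y|_*^2$. There is $\xi'$ with values in this span, constant on $B(x,t)$ and equal to $\xi$ outside $B(x,2t-2)$, such that $\mathfrak e_{B(x,2t)}(\xi')\le C\mathfrak e_{\sA}(\xi)$.
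\item For real $\xi$ on $\sA$ there is $\xi'$, equal to $\xi$ in $B(x,3t/2)$ and constant outside $B(x,2t-2)$, such that $\cE_{\sA}(\nabla\xi')\le C\cE_{\sA}(\nabla\xi)$.
\end{enumerate}
\end{lemma}

\begin{proof}
A path of faces from radius $1.6t$ to radius $1.9t$ crosses at least $t/9$ strong edges. For $1\le i\le t/9$, take the faces that can be reached from $B(x,1.6t)$ by crossing fewer than $i$ strong edges, and fill in their holes. The edges separating this set from the rest of $\Lambda$ are strong. By planarity they form a circuit or a path with both ends on the boundary. These curves are edge-disjoint, and each has at least $t/2$ edges. By Cauchy--Schwarz,
\[
 \sum_{e\in\sA\text{ strong}}|A_e|\le Ct\,\eps\,\cE_{\sA}(A)^{1/2}.
\]
Averaging over the curves proves (a).

For (b), the same averaging gives a curve on which $\xi$ has oscillation at most $\varrho=C\eps\,\cE_{\sA}(\nabla\xi)^{1/2}$, and which contains a vertex $y_0$ with $|\xi_{y_0}|_*^2\le Ct^{-2}\sum_{\sA}|\xi_y|_*^2$. Let $\mathsf p$ be the radial projection onto the ball of radius $\varrho$. Let $\chi$ be a $C/t$-Lipschitz cutoff, equal to $0$ within radius $1.1t$ and to $1$ beyond radius $1.4t$. On the inner side of the curve put
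\[
 \xi'=\xi_{y_0}+\chi\,\mathsf p(\xi-\xi_{y_0}),
\]
and elsewhere put $\xi'=\xi$. The two definitions agree on the curve. Since $\mathsf p$ is a contraction, $|\nabla\xi'|\le|\nabla\xi|+C\varrho/t$ in $\sA$. Also $\sum_{\sA}s_e\le Ct^2$, and $\xi'_y$ is a convex combination of $\xi_y$ and $\xi_{y_0}$. This proves (b). For (c), do the same on the outer side of the curve.
\end{proof}

A block is \emph{clean} if it is elliptic and contains no tiny edge, no face of a mark and no vortex. Otherwise it is \emph{bad}. For a point source we call the block of $y_1$ the \emph{pin}, and always count it as bad. Distances between blocks are measured between fixed representative faces. For a set $K$ of blocks put
\[
 \cost(K)=\#\{\text{marks in }K\}+\#\{\text{tiny edges in }K\}+\tfrac18\sum_{e\in K}(s_e-\ell)_+ .
\]

Let $L_0=\ell^2$, $L_{j+1}=L_j^{3/2}$ and $t_j=L_j^{6/5}$. Let $J$ be the largest index with $L_J\le r^{1/10}$, so that $L_J\ge r^{1/15}$. We remove bad blocks in levels $j=0,\dots,J-1$. Those not yet removed are \emph{alive}. Let $s^{(j)}$ equal $1$ on the blocks removed before level $j$, and $s$ elsewhere. For $s^{(j)}$, every block that is not alive is elliptic.

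At level $j$, join alive blocks at distance at most $L_{j+1}/4$. A component $K$ is \emph{small} if its diameter is at most $2L_j$. Let $x_K$ be its first representative face. A small component is \emph{tame} if it does not contain the pin, $\cost(K)\le L_j^\eta$, and some form $\omega$ supported in $B(x_K,2t_j)$ satisfies
\begin{equation}\label{eq:tame}
 \curl\omega=2\pi q1_K,\qquad \cE(\omega)\le L_j^\eta\quad\text{for the conductances }s^{(j)}.
\end{equation}
The absolute constant $\eta\in(0,1/10]$ is fixed in \eqref{eq:decay}. We remove all tame components, and call them the \emph{clusters} of level $j$. The blocks alive at the end form the set $\Sigma$ of \emph{survivors}.

Reversing the sign of $q$ on a cluster changes nothing in this procedure. In \eqref{eq:mixture} we may therefore average the inner integral over independent signs for all clusters.

\section{Integration around each cluster}\label{sec:integration}

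Near a cluster the action is not convex. Heuristically, a cluster with a random sign is a polarizable impurity, and it has little effect on the stiffness of a much larger box. We show that integrating out such a box restores convexity.

\begin{proposition}\label{prop:heal}
For each datum and $0\le j\le J$ there are a partition of $\sE$ into cells $\Delta$ and even $C^2$ functions $H_\Delta$ of $(k_e)_{e\in\Delta}$ with the following properties. Here $\cE$ refers to $s^{(j)}$.
\begin{enumerate}[\upshape(a)]
\item A cell is either a single edge, with $H_\Delta=\frac12\cE_\Delta$, or a \emph{composite} cell attached to a cluster $K$ of level $i<j$. A composite cell lies in $\Box_\Delta=B(x_K,L_{i+1}/16)$. Its function $H_\Delta$ depends only on the conductances in $\Box_\Delta$ and on the data of the clusters.
\item Let $a_j=\prod_{i<j}(1+L_i^{-\eta})\le2$. At every point $k$, for all gradients $v$,
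\begin{equation}\label{eq:sharp}
 a_j^{-1}\cE_\Delta(v)\le H_\Delta''[v,v]\le a_j\cE_\Delta(v).
\end{equation}
For composite cells and arbitrary forms $A$ on $\Delta$ we also have
\begin{equation}\label{eq:crude}
 |H_\Delta''[A,v]|\le\eps^{-1}L_j|A|\,\cE_\Delta(v)^{1/2},\qquad |H_\Delta''[A,A]|\le\eps^{-2}L_j^2|A|^2 .
\end{equation}
\item Let $q^{(j)}$ and $M^{(j)}$ be the parts of $q$ and $M$ in the blocks alive at the start of level $j$. For every $f\in\R^\Lambda$, the inner integral in \eqref{eq:mixture}, averaged over the signs of the clusters of level below $j$, equals
\[
 \int_{\curl k=f+2\pi q^{(j)}}e^{-\sum_\Delta H_\Delta(k)}M^{(j)}(k)\,\dd k .
\]
\end{enumerate}
\end{proposition}

We use two standard facts. Let $H$ be a $C^2$ function with bounded Hessian on a Euclidean space, uniformly convex along a subspace $\cX$. Let $\E$ refer to the probability measure proportional to $e^{-H(y+\theta)}\dd\theta$ on $\cX$, and put $\Psi(y)=-\log\int_{\cX}e^{-H(y+\theta)}\dd\theta$. The Helffer--Sj\"ostrand formula \cite{HS94,NS97}, in variational form, states that
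\begin{equation}\label{eq:HS}
 \Psi''[v,v]=\min_\xi\E\big(H''[v+\xi,v+\xi]+\|D\xi\|_{\mathrm{HS}}^2\big),
\end{equation}
where $\xi$ runs over the $\cX$-valued fields in the Sobolev space $H^1$ of this measure. Second, suppose that $H''\ge\frac12\|\cdot\|^2$ on $\cX$ for some Euclidean norm, and that $F$ is $1$-Lipschitz for this norm. Then \cite{BL76,BGL14}
\begin{equation}\label{eq:conc}
 \Var F\le2,\qquad \E\,e^{c(F-\E F)^2}\le2 .
\end{equation}

\begin{proof}[Proof of Proposition~\ref{prop:heal}]
For $j=0$ all cells are single edges. Assume the result for $j$, and let $K$ be a cluster of level $j$. Write $B(t)=B(x_K,t)$, and take $\omega$ as in \eqref{eq:tame}. Let $\Omega$ be the union of the cells meeting $B(L_{j+1}/20)$, and $\Omega_0$ the union of those meeting $B(2t_j)$. Existing cells have diameter at most $L_j$, so $\Omega\subset B(L_{j+1}/16)$ and $\Omega_0\subset B(3t_j)$. The box $B(L_{j+1}/16)$ is far from all other alive blocks, and is disjoint from the boxes of the other clusters of level $j$. We can thus treat each cluster separately.

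Put $H=\sum_{\Delta\subset\Omega}H_\Delta$. Below, $\cE$ and $\cE'$ are the energies on $\Omega$ for $s^{(j)}$ and $s^{(j+1)}$. They differ only on $\Omega_0$.

\smallskip
\textbf{Step 1.} Let $\cX$ be the space of functions supported on the vertices all of whose edges are in $\Omega$. Let $M_K$ collect the factors of $M$ in $K$, and define
\begin{equation}\label{eq:G}
 e^{-G(k)}=\frac12\sum_{\tau=\pm1}\int_{\cX}\big(e^{-H}M_K\big)(k+\tau\omega+\nabla\theta)\,\dd\theta .
\end{equation}
Then $G$ is even and invariant under $\nabla\cX$. Let $\Pi$ be the $\cE'$-orthogonal projection onto $\nabla\cX$. Make $\Omega$ a new cell, with
\[
 H_\Omega(k)=G(k)+\tfrac12\cE'(\Pi k)+\text{const}.
\]
Choose the constant so that $\int_{\cX}e^{-H_\Omega(k+\nabla\theta)}\dd\theta=e^{-G(k)}$. No other factor depends on the edges of $\Omega$, so (c) follows from Fubini's theorem. Property (a) is clear, and it remains to prove (b).

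\smallskip
\textbf{Step 2.} Give $(\tau,\theta)$ the law proportional to the integrand in \eqref{eq:G}. Suppose that $F(\tau,\theta)$ is defined for $\tau\in[-1,1]$, with $|\partial_\phi F|\le\Gamma\cE(\nabla\phi)^{1/2}$ for $\phi\in\cX$ and $|\partial_\tau F|\le\Gamma\cE(\omega)^{1/2}$. We claim that
\begin{equation}\label{eq:var}
 \Var F\le C\Gamma^2L_j^\eta .
\end{equation}
Let $\mu_\tau$ be the law proportional to $e^{-H(k+\tau\omega+\nabla\theta)}\dd\theta$. The form $\omega$ has no curl in the box of any old composite cell, so it is a gradient on each old cell. By \eqref{eq:sharp}, the function $H'[\omega]$ is $2\cE(\omega)^{1/2}$-Lipschitz in $\theta$. Hence, by \eqref{eq:conc},
\[
 |\partial_\tau\mu_\tau(F)|=\big|\mu_\tau(\partial_\tau F)-\Cov_{\mu_\tau}(F,H'[\omega])\big|\le C\Gamma L_j^{\eta/2}.
\]
Given $\tau$, the law of $\theta$ has density at most $e^{C\cost(K)}$ with respect to $\mu_\tau$. Jensen's inequality and \eqref{eq:conc} bound the conditional mean of $(F-\mu_\tau(F))^2$ by $C\Gamma^2L_j^\eta$. This proves \eqref{eq:var}.

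\smallskip
\textbf{Step 3.} Let $\cX_0\subset\cX$ consist of the functions that are constant on the vertices of $\Omega_0$. Fix a gradient $v=\nabla\xi_0$. Adding an element of $\cX$ to $\xi_0$ does not affect the derivatives of $G$, so we take $\xi_0$ constant on $\Omega_0$. Put
\[
 E_1=\min_{\xi\in\xi_0+\cX}\cE'(\nabla\xi),\qquad E_0=\min_{\xi\in\xi_0+\cX_0}\cE(\nabla\xi)\ \ge E_1 .
\]
Let $H_{\rm out}$ be the sum of $H_\Delta$ over the cells in $\Omega\setminus\Omega_0$, and set
\[
 \Psi(\alpha,\theta)=-\log\int_{\cX_0}e^{-H_{\rm out}(k+\alpha v+\nabla\theta+\nabla\theta_0)}\dd\theta_0 .
\]
By \eqref{eq:HS}, $\partial_\alpha^2\Psi$ is the minimum of
\[
 \mathcal Q(\xi)=\E\Big(H_{\rm out}''[\nabla\xi,\nabla\xi]+\sum_y|D\xi_y|^2\Big)
\]
over random fields $\xi$ with values in $\xi_0+\cX_0$. Dropping the second term, or testing with a deterministic field, gives
\begin{equation}\label{eq:Psi}
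 a_j^{-1}E_0\le\partial_\alpha^2\Psi\le a_jE_0 .
\end{equation}

Let $\xi^*$ be the minimizer. We show that it has little energy near $K$. Regard $\xi^*$ as $L^2$-valued, with $|\cdot|_*=\|D\,\cdot\|_{L^2}$, and put $\mathfrak e(t)=\mathfrak e_{B(t)}(\xi^*)$. For $3t_j\le t\le L_{j+1}/100$, Lemma~\ref{lem:annulus}(b) gives an admissible competitor. It differs from $\xi^*$ only on cells inside $B(3t)$. Minimality and \eqref{eq:sharp} yield $\mathfrak e(t)\le C(\mathfrak e(3t)-\mathfrak e(t))$, that is,
\[
 \mathfrak e(t)\le\tfrac C{C+1}\,\mathfrak e(3t).
\]
We iterate, using $t_j/L_{j+1}=L_j^{-3/10}$. This gives an absolute constant $\eta\in(0,1/10]$ with
\begin{equation}\label{eq:decay}
 \mathfrak e(7t_j)\le CL_j^{-3\eta}E_0 .
\end{equation}
The same argument shows that the minimizer for $E_1$ has energy at most $CL_j^{-3\eta}E_1$ in $B(7t_j)$. Making it constant on $B(3t_j)$ by Lemma~\ref{lem:annulus}(b), we get
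\begin{equation}\label{eq:E0}
 E_0\le(1+CL_j^{-3\eta})E_1 .
\end{equation}

\smallskip
\textbf{Step 4.} The field $\xi^*$ is $\mathcal Q$-orthogonal to all $\cX_0$-valued fields. Polarizing \eqref{eq:HS} therefore gives $\partial_\phi\partial_\alpha\Psi=\mathcal Q(\xi^*,\phi')$ for $\phi\in\cX$ and any $\phi'\in\phi+\cX_0$. Apply Lemma~\ref{lem:annulus}(c) to $\phi$ with $t=3t_j$, and subtract a constant. This produces such a $\phi'$ supported in $B(6t_j)$, with $\cE(\nabla\phi')\le C\cE(\nabla\phi)$. By \eqref{eq:sharp} and \eqref{eq:decay},
\[
 |\partial_\phi\partial_\alpha\Psi|\le C(L_j^{-3\eta}E_0)^{1/2}\cE(\nabla\phi)^{1/2}.
\]
So $\Var(\partial_\alpha\Psi)\le CL_j^{-2\eta}E_0$ by \eqref{eq:var}.

The factor $M_K$ and the form $\omega$ live on $\Omega_0$, where $v$ and $\nabla\cX_0$ vanish. Integrating first over $\cX_0$ in \eqref{eq:G}, we find
\[
 G''[v,v]=\E\,\partial_\alpha^2\Psi-\Var(\partial_\alpha\Psi)\qquad\text{at }\alpha=0 .
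\]
With \eqref{eq:Psi} and \eqref{eq:E0}, this lies between $a_{j+1}^{-1}E_1$ and $a_{j+1}E_1$ when $\ell$ is large. Every gradient $v$ satisfies $\cE'(v)=E_1+\cE'(\Pi v)$, so \eqref{eq:sharp} follows for $\Omega$.

\smallskip
\textbf{Step 5.} By tameness, $s_e^{(j)}\le L_j^2$ on $\Omega$, so \eqref{eq:crude} holds for all old cells in $\Omega$. With $\widetilde H=H-\log M_K$ we have
\[
 G''[A,A']=\E\widetilde H''[A,A']-\Cov\big(\widetilde H'[A],\widetilde H'[A']\big).
\]
The first two derivatives of $\log M_K$ are bounded by $CL_j^\eta$. Step 2 applies to $H'[A]$ with $\Gamma=\eps^{-1}L_j|A|$. Represent $v$ by the minimizer for $E_0$. Then $M_K$ is constant in this direction, and Step 2 applies to $H'[v]$ with $\Gamma=2E_0^{1/2}$. We obtain \eqref{eq:crude} for $H_\Omega$, with $L_j$ replaced by $CL_j^{1+\eta}\le L_{j+1}$.
\end{proof}

From now on take $j=J$, so that $\cE$ refers to $s^{(J)}$. Put
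\[
 \mathcal Z_s(F)=\int_{\curl k=F}e^{-\sum_\Delta H_\Delta(k)}\dd k,\qquad
 \cE^*=\min\{\cE(A):\curl A=f+2\pi q1_\Sigma\}.
\]

\begin{corollary}\label{cor:convex}
For $f$ as in Proposition~\ref{prop:stiff}, we have $\mathcal Z_s(f+2\pi q1_\Sigma)\le e^{\nu-\cE^*/16}\mathcal Z_s(0)$.
\end{corollary}

\begin{proof}
Let $\curl A=F=f+2\pi q1_\Sigma$. The box of a composite cell contains no survivor. Summing $f$ along rows, we can therefore write $A=v+A'$ there, with $v$ a gradient and $\max|A'_e|\le\sum_{\Box_\Delta}|f|$. Then \eqref{eq:sharp} and \eqref{eq:crude} give
\[
 H_\Delta''[A,A]\ge\tfrac18\cE_\Delta(A)-6\eps^{-2}L_J^2|A'|^2 .
\]
For a point source $A'=0$, since the pin survives. For a spread source, each face is in at most $J$ boxes. So the errors add up to at most $C\eps^{-2}JL_J^6\,\nu/r\le\nu$. By \eqref{eq:HS}, the function $\alpha\mapsto-\log\mathcal Z_s(\alpha F)$ has second derivative at least $\cE^*/8-\nu$. It is even, and the claim follows.
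\end{proof}

\section{Counting the surviving blocks}\label{sec:counting}

The clusters have been removed by an identity, however many there were. It remains to show that survivors are rare. We compare a datum with those obtained by cleaning its survivors.

A component that contains a survivor consists of survivors, because components only merge and are removed as a whole. So at each level $j$, the other components are more than $L_{j+1}/4$ away from $\Sigma$. It follows that replacing the data on $\Sigma$ by clean data changes neither the clusters nor the composite cells and their functions. The edges of $\Sigma$ are single cells.

Fix $\Sigma$ and the data outside it, and keep the composite cells fixed. Let $\mathbf P$ be the law of $(s_e)_{e\in\Sigma}$ proportional to $\mathcal Z_s(0)\prod_ee^{-s_e/2}\dd s_e$, with each $s_e\ge\eps^2$.

\begin{lemma}\label{lem:conductances}
Conditionally on all other conductances,
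\begin{equation}\label{eq:tails}
 \mathbf P(s_e\le t)\le C\sqrt t,\qquad \mathbf P(s_e\ge t)\le Ce^{-t/2}.
\end{equation}
For suitable $c_0,C_0$, conditionally on the conductances outside a block of $\Sigma$, that block is elliptic with probability at least $1-e^{-\ell}$.
\end{lemma}

\begin{proof}
Omit the term of $e$. The remaining measure on gradients is even and log-concave by \eqref{eq:sharp}. By Pr\'ekopa's theorem \cite{BL76}, so is the density $\mu$ of $k_e$. The conditional density of $s_e$ is proportional to $e^{-s/2}\varphi(s)$, where $\varphi(s)=\int e^{-sk^2/2\eps^2}\mu(k)\,\dd k$. The function $\varphi$ is nonincreasing. Since $\mu$ is even and unimodal, $\sqrt s\,\varphi(s)$ is nondecreasing. Comparison with $\varphi(1)$ gives \eqref{eq:tails}.

By a union bound, the condition on paths fails with probability at most $C\ell^28^\ell(C\sqrt{c_0})^{\ell/8}$. By the exponential Markov inequality, the condition on the sum fails with probability at most $C^{\ell^2}e^{-C_0\ell^2/4}$. Now take $c_0$ small and $C_0$ large.
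\end{proof}

Let $I_j$ be the number of small components of $\Sigma$ at level $j$ that do not contain the pin. None of them is tame, and this costs energy.

\begin{lemma}\label{lem:energy}
We have $4500\sum_{j<J}I_j\log L_j\le\cE^*/48+\cost(\Sigma)$.
\end{lemma}

\begin{proof}
Let $A$ attain $\cE^*$, and let $K$ be counted by $I_j$. In $B(x_K,2t_j)$ we have $s^{(J)}=s^{(j)}$, and the only survivors are those of $K$. The sum of $|f|$ over this box is zero for a point source, and at most $CL_J^2/r\le\pi$ for a spread source. There are three cases.

First, we may have $\cost(K)>L_j^\eta$. This happens for at most $L_j^{-\eta}\cost(\Sigma)$ components of level $j$.

Second, $B(x_K,t_j/2)$ may be interior with $\sum_Kq\ne0$. Apply Lemma~\ref{lem:annulus}(a) on the dyadic annuli between radii $4L_j$ and $t_j/2$. There $A$ has energy at least $c\eps^{-2}\log L_j$. These regions are disjoint for all $K$ and $j$. Indeed, a component of lower level is either contained in $K$, and then its region lies in $B(x_K,3L_j)$, or is more than $L_{j+1}/4$ away.

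In the remaining case, solve $\curl A'=f$ in $B(x_K,2t_j)$ by summing along rows. Since $s_e\le L_j^2$ there, $\cE(A')\le1$ for large $r$. The form $A-A'$ has zero circulation along every circuit in $B(x_K,2t_j)\setminus B(x_K,t_j)$, so it is a gradient there. Lemma~\ref{lem:annulus}(c) turns it into a form $\omega$ supported in $B(x_K,2t_j)$, with
\[
 \curl\omega=2\pi q1_K,\qquad\cE(\omega)\le C\big(\cE_{B(x_K,2t_j)}(A)+1\big).
\]
As $K$ is not tame, $A$ has energy at least $cL_j^\eta$ in this box. The boxes of one level are disjoint.

Adding the three cases gives
\[
 \sum_jI_j\log L_j\le C\Big(\eps^2+\sum_jL_j^{-\eta}\log L_j\Big)\big(\cE^*+\cost(\Sigma)\big).
\]
The prefactor is as small as we wish when $\ell$ is large and $\eps$ is small.
\end{proof}

Let $\Sigma'$ be $\Sigma$ without the pin. Let $P_j$ be the largest size of a subset of $\Sigma$ whose points are more than $L_j$ away from each other and from the pin.

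\begin{lemma}\label{lem:entropy}
We have
\begin{equation}\label{eq:packing}
 \sum_{j\le J}P_j\log L_j\le4|\Sigma'|\log L_0+6\sum_{j<J}I_j\log L_j
\end{equation}
and
\begin{equation}\label{eq:entropy}
 \sum_\Sigma L_0^{-150|\Sigma'|}\prod_{j\le J}L_j^{-600P_j}\le Ce^{|\Lambda|r^{-10}} .
\end{equation}
\end{lemma}

\begin{proof}
Take a set attaining $P_{j+1}$. At most $I_j$ of its points lie in small components of level $j$. Each other point has a partner in $\Sigma$ at a distance in $(L_j,L_j+L_{j+1}/4]$. These points and their partners are admissible for $P_j$, so $P_{j+1}\le P_j/2+I_j$. Multiply by $\log L_{j+1}=\frac32\log L_j$ and sum to get \eqref{eq:packing}.

For \eqref{eq:entropy}, use nested dyadic grids, where the squares of level $j$ have side in $(L_j,2L_j]$. Call such a square \emph{far} if it is more than $L_j$ away from the pin, or if there is no pin. Subsquares of far squares are far. At most $4P_j$ far squares of level $j$ meet $\Sigma$. So we may give weight $L_j^{-150}$ to each of these squares, and weight $L_0^{-150}$ to each point of $\Sigma'$.

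Let $z_j$ be the largest total weight of the nonempty subsets of a far square of level $j$. Then $z_0\le L_0^{-150}$ and
\[
 z_{j+1}\le L_{j+1}^{-150}\big((1+z_j)^{4L_j}-1\big),
\]
so $z_j\le L_j^{-150}$ by induction. There are at most $|\Lambda|$ squares of level $J$, and at most $36L_j$ maximal far squares of level $j<J$. At most $36L_0^2$ points lie in no far square. The sum is therefore at most $C\exp(|\Lambda|L_J^{-150})$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:stiff}]
Fix $\Sigma$ and the data outside it. By Proposition~\ref{prop:heal}(c) and Corollary~\ref{cor:convex}, the averaged inner integral in \eqref{eq:mixture} is at most
\[
 e^{\nu-\cE^*/16}\,\mathcal Z_s(0)\,\sup M^{(J)}.
\]
Split $e^{-\cE^*/16}$ into three equal factors. The first is bounded by Lemma~\ref{lem:energy}.

The second gives the decay in $\lambda$. At most $P_J$ of the annuli $B(y_i,r'/2)\setminus B(y_i,r)$ contain the representative of a survivor. In each other annulus, the circulation of the minimizer around $y_i$ lies in $\lambda_i+2\pi\Z$, so it has modulus at least $|\lambda_i|$. Lemma~\ref{lem:annulus}(a) gives energy at least $c\lambda_i^2\log(r'/r)$ there. Since $r'/r\le L_J^{15}$, we conclude that
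\[
 e^{-\cE^*/48}\le L_J^{150P_J}\prod_i(r'/r)^{-c\lambda_i^2}.
\]

The third controls the sum over $q$. If $\underline s_x$ is the least conductance on a side of $x$, then $\cE^*\ge c\eps^{-2}\sum_{x\in\Sigma}\underline s_xq_x^2$. Let $\mathcal N$ be the sum, within $\Sigma$, of the sizes of the marks and the numbers of tiny edges, of vortex faces with no tiny side, and of non-elliptic blocks. Every block of $\Sigma'$ is bad, so $|\Sigma'|\le2\mathcal N$. We may thus insert the factor $e^{\ell\mathcal N/4-\ell|\Sigma'|/8}\ge1$, and then drop all restrictions on the data in $\Sigma$. We claim that
\begin{equation}\label{eq:local}
 \mathbf E\sum_{\mathcal M,q}\sup M^{(J)}\,\exp\Big(\cost(\Sigma)+\tfrac14\ell\mathcal N-c\eps^{-2}\sum_x\underline s_xq_x^2\Big)\le C^{|\Sigma|}.
\end{equation}
The marks contribute at most $\prod_Y(1+4e(\delta e^{\ell/4})^{|Y|})\le2^{|\Sigma|}$ for small $\delta$. A face with no tiny side contributes at most $1+Ce^{\ell/4-c/\eps}$. Any other face contributes at most $C$, because $s_e\ge\eps^2$. What remains is a product over the blocks of
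\[
 e^{\frac\ell41_{\{\text{not elliptic}\}}}\prod_e(Ce^{\ell/4})^{1_{\{s_e\le\eps\}}}e^{(s_e-\ell)_+/8}.
\]
By Cauchy--Schwarz and Lemma~\ref{lem:conductances}, each of these has conditional mean at most $C$, for $\ell$ large and then $\eps$ small. This proves \eqref{eq:local}.

Lemma~\ref{lem:conductances} also shows that, with $\mathbf P$-probability at least $2^{-|\Sigma|}$, all blocks of $\Sigma$ are elliptic and have no tiny edge. So the normalizing constant of $\mathbf P$ is at most $2^{|\Sigma|}$ times the contribution to $Z(0)$ of the data that are clean on $\Sigma$ and agree with the given data outside. Sum over the data outside $\Sigma$. The total contribution of $\Sigma$ to $Z(f)$ is at most
\[
 e^\nu Z(0)\prod_i(r'/r)^{-c\lambda_i^2}\times C^{|\Sigma|}e^{-\ell|\Sigma'|/8}L_J^{150P_J}\prod_{j<J}L_j^{-4500I_j}.
\]
Recall that $L_0=\ell^2$. By \eqref{eq:packing}, for large $\ell$ the part after the product sign $\times$ is at most $C$ times the summand in \eqref{eq:entropy}. Summing over $\Sigma$ proves \eqref{eq:stiff}.
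\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo:main}]
Choose $\beta_+$ so that $\eps=-\log u\le\eps_0$ for $\beta\ge\beta_+$. Take $b_*$ from Proposition~\ref{prop:dual}, with $\delta$ a sufficiently small absolute constant. By \eqref{eq:profile}, it suffices to estimate $Z(\lambda1_{x_0})/Z(0)$.

Let $\beta\ge\beta_+$. The upper bound in \eqref{eq:rough} is Proposition~\ref{prop:stiff} with $r=\sqrt R$ and $r'=R/3$; bounded values of $R$ only affect the constants. The Dirichlet Green function of $\Lambda$ gives a form with $\curl A=\lambda1_{x_0}$ and $|A|^2\le C\lambda^2\log R$. So the lower bound follows from \eqref{eq:jensen}.

For small $\beta$ we have $w_\eps=1+O(u)$. Expand every factor of \eqref{eq:Z} around $1$. The integral over $\theta$ factorizes over connected sets of edges, whose activities are exponentially small in their size. If such a set contains no circuit around $x_0$, then $A$ is a gradient on it, and its activity does not depend on $\lambda$. The cluster expansion thus bounds $|\log(Z(\lambda1_{x_0})/Z(0))|$ by a constant, which gives \eqref{eq:rigid}.

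Finally, $\sum_t\rho_R(t)=\widehat\rho_R(0)$. Since $\widehat\rho_R\ge0$, we have $\max_t|\rho_R(t)|=\frac1{2\pi}\int_{-\pi}^\pi\widehat\rho_R$. The statement about the width follows.
\end{proof}

\section{The static potential}\label{sec:potential}

Theorem~\ref{theo:luscher} says that $V$ is concave by a definite amount on every scale. The reason is that a string near the side of a loop stays close to height zero, while a string in the middle of a wide loop does not. This makes the Cauchy--Schwarz inequality behind concavity lose a fixed factor along each stretch of the loop.

\begin{proof}[Proof of Theorem~\ref{theo:luscher}]
By \eqref{eq:dual}, $0<W(R,T)\le N(Cz)^{RT}$. Hence $\sigma>0$, after decreasing $b_*$ if necessary.

Write $[\,\cdot\,]_{a,a'}$ for the series $[\,\cdot\,]_\gamma$ of the rectangle $[-a,a'+1]\times[0,T]$. Let $O$ be a bounded real function of the heights in the row $\{0\le x_1\le1\}$. We claim that
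\begin{equation}\label{eq:RP}
 [O]_{a,a'}^2\le[1]_{a,a}\,[O^2]_{a',a'} .
\end{equation}
This is a form of reflection positivity \cite{OS78}. Work in a finite box symmetric about $x_1=1/2$. Fix the part $S_0$ of the surface that crosses this hyperplane, and sum over the rest. Use the gauge in which the crossing edges carry the identity. A plaquette of $S_0$ then contributes a nonnegative combination of terms $\pi_{ij}(Q_{e'})\overline{\pi_{ij}(Q_e)}$, where $\pi$ is a representation and $e'$ is the mirror image of $e$. Likewise, $W_\gamma$ is a sum of matrix entries of its right half times the conjugate entries of its left half. The total weight of $S_0$ is thus a positive semidefinite kernel in $(a,a')$. The string, and hence the law of the heights in the row, depends only on $S_0$. Cauchy--Schwarz in the sum over $S_0$ and these heights gives \eqref{eq:RP} in the finite box. It passes to the limit by the absolute convergence of \eqref{eq:surfaces}.

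Let $K\ge100$ be an integer, let $a$ be large depending on $K$, and put $a'=Ka$ and $\nu=\lfloor T/3a'\rfloor$. Choose faces $y_1,\dots,y_\nu$ in the row, spaced $3a'$ apart and more than $a'$ away from its ends. Let $f_i$ be uniform on the $a$ consecutive faces of the row starting at $y_i$. Take
\[
 O=\prod_{i=1}^\nu\frac{\sin\langle f_i,h\rangle}{\langle f_i,h\rangle}=2^{-\nu}\int_{[-1,1]^\nu}e^{i\langle\sum_j\lambda_jf_j,\,h\rangle}\,\dd\lambda .
\]

In the rectangle $(a,a')$, each $f_i$ is the curl of a form that equals $\pm1/a$ on the $a(a+1)$ edges between its support and the left side, and vanishes elsewhere. These forms have disjoint supports and squared norms at most $2$. By \eqref{eq:dual} and \eqref{eq:jensen},
\[
 [O]_{a,a'}\ge e^{-C\nu}\,W(a+a'+1,T).
\]
The function $O^2$ is the Fourier transform of a density bounded by $1$ on $[-2,2]^\nu$. Apply Proposition~\ref{prop:stiff} in the rectangle $(a',a')$, with $r=a$ and $r'=a'$. For large $a$ and $T$ we have $|\Lambda|r^{-10}\le\nu$, and integrating \eqref{eq:stiff} gives
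\[
 [O^2]_{a',a'}\le\big(C/\sqrt{\log K}\big)^\nu\,W(2a'+1,T).
\]
The constants in these two bounds do not depend on $K$. Fix $K$ so large that \eqref{eq:RP} yields
\[
 W(a+a'+1,T)^2\le e^{-\nu}\,W(2a+1,T)\,W(2a'+1,T).
\]
Letting $T\to\infty$, we obtain
\[
 2V(a+a'+1)-V(2a+1)-V(2a'+1)\ge\frac1{3a'} .
\]
By concavity, the left side is at most $(a'-a)\big(V(2a+2)-V(2a+1)-\sigma\big)$. This proves \eqref{eq:luscher} for all large odd $R$. The increments of $V$ are nonincreasing, so it holds for every $R\ge1$ with a smaller $c$.
\end{proof}

\begin{thebibliography}{AHPS21}

\bibitem[AHPS21]{AHPS21} M.~Aizenman, M.~Harel, R.~Peled and J.~Shapiro. Depinning in integer-restricted Gaussian fields and BKT phases of two-component spin models. arXiv:2110.09498 (2021).

\bibitem[Bac86]{Bac86} C.~Bachas. Concavity of the quarkonium potential. \emph{Phys. Rev. D} \textbf{33} (1986), 2723--2725.

\bibitem[BGL14]{BGL14} D.~Bakry, I.~Gentil and M.~Ledoux. \emph{Analysis and geometry of Markov diffusion operators}. Springer, 2014.

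\bibitem[BH13]{BH13} S.~Bravyi and J.~Haah. Quantum self-correction in the 3D cubic code model. \emph{Phys. Rev. Lett.} \textbf{111} (2013), 200501.

\bibitem[BL76]{BL76} H.~J. Brascamp and E.~H. Lieb. On extensions of the Brunn--Minkowski and Pr\'ekopa--Leindler theorems, including inequalities for log concave functions, and with an application to the diffusion equation. \emph{J. Funct. Anal.} \textbf{22} (1976), 366--389.

\bibitem[Bor84]{Bor84} C.~Borgs. Translation symmetry breaking in four dimensional lattice gauge theories. \emph{Comm. Math. Phys.} \textbf{96} (1984), 251--284.

\bibitem[BPR24]{BPR24} R.~Bauerschmidt, J.~Park and P.-F. Rodriguez. The Discrete Gaussian model, I. Renormalisation group flow at high temperature. \emph{Ann. Probab.} \textbf{52} (2024).

\bibitem[BS11]{BS11} M.~Biskup and H.~Spohn. Scaling limit for a class of gradient fields with nonconvex potentials. \emph{Ann. Probab.} \textbf{39} (2011), 224--251.

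\bibitem[CDM09]{CDM09} C.~Cotar, J.-D. Deuschel and S.~M\"uller. Strict convexity of the free energy for a class of non-convex gradient models. \emph{Comm. Math. Phys.} \textbf{286} (2009), 359--376.

\bibitem[DEG26]{DEG26} P.~Dario, D.~van Engelenburg and C.~Garban. The impact of disorder and non-convex interactions on delocalisation of height functions. arXiv:2604.24743 (2026).

\bibitem[Dob72]{Dob72} R.~L. Dobrushin. Gibbs state describing coexistence of phases for a three-dimensional Ising model. \emph{Theory Probab. Appl.} \textbf{17} (1972), 582--600.

\bibitem[FS81]{FS81} J.~Fr\"ohlich and T.~Spencer. The Kosterlitz--Thouless transition in two-dimensional abelian spin systems and the Coulomb gas. \emph{Comm. Math. Phys.} \textbf{81} (1981), 527--602.

\bibitem[FV17]{FV17} S.~Friedli and Y.~Velenik. \emph{Statistical mechanics of lattice systems}. Cambridge University Press, 2017.

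\bibitem[HHH81]{HHH81} A.~Hasenfratz, E.~Hasenfratz and P.~Hasenfratz. Generalized roughening transition and its effect on the string tension. \emph{Nucl. Phys. B} \textbf{180} (1981), 353--367.

\bibitem[HS94]{HS94} B.~Helffer and J.~Sj\"ostrand. On the correlation for Kac-like models in the convex case. \emph{J. Stat. Phys.} \textbf{74} (1994), 349--409.

\bibitem[IPZ80]{IPZ80} C.~Itzykson, M.~E. Peskin and J.-B. Zuber. Roughening of Wilson's surface. \emph{Phys. Lett. B} \textbf{95} (1980), 259--264.

\bibitem[Kar82]{Kar82} F.~Karsch. SU(N) gauge theory couplings on asymmetric lattices. \emph{Nucl. Phys. B} \textbf{205} (1982), 285--300.

\bibitem[KP86]{KP86} R.~Koteck\'y and D.~Preiss. Cluster expansion for abstract polymer models. \emph{Comm. Math. Phys.} \textbf{103} (1986), 491--498.

\bibitem[Lam22]{Lam22} P.~Lammers. Height function delocalisation on cubic planar graphs. \emph{Probab. Theory Related Fields} \textbf{182} (2022), 531--550.

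\bibitem[LL26]{LL26} B.~Laslier and E.~Lubetzky. GFF for 3D Ising interfaces in three moves of Tetris. arXiv:2611.16943 (2026).

\bibitem[LMW81]{LMW81} M.~L\"uscher, G.~M\"unster and P.~Weisz. How thick are chromo-electric flux tubes? \emph{Nucl. Phys. B} \textbf{180} (1981), 1--12.

\bibitem[LSW80]{LSW80} M.~L\"uscher, K.~Symanzik and P.~Weisz. Anomalies of the free loop wave equation in the WKB approximation. \emph{Nucl. Phys. B} \textbf{173} (1980), 365--396.

\bibitem[L\"us81]{Lus81} M.~L\"uscher. Symmetry-breaking aspects of the roughening transition in gauge theories. \emph{Nucl. Phys. B} \textbf{180} (1981), 317--329.

\bibitem[NS97]{NS97} A.~Naddaf and T.~Spencer. On homogenization and scaling limit of some gradient perturbations of a massless free field. \emph{Comm. Math. Phys.} \textbf{183} (1997), 55--84.

\bibitem[OS78]{OS78} K.~Osterwalder and E.~Seiler. Gauge field theories on a lattice. \emph{Ann. Physics} \textbf{110} (1978), 440--471.

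\bibitem[OS25]{OtS25} S.~Ott and F.~Schweiger. Quantitative delocalization for solid-on-solid models at high temperature and arbitrary tilt. arXiv:2505.16804 (2025).

\bibitem[Sei78]{Sei78} E.~Seiler. Upper bound on the color-confining potential. \emph{Phys. Rev. D} \textbf{18} (1978), 482--483.

\bibitem[She26]{She26} H.~Shen. Anisotropic lattice Yang--Mills: mass gap at semi-strong couplings. arXiv:2611.39042 (2026).

\bibitem[Wid71]{Wid71} K.-O. Widman. H\"older continuity of solutions of elliptic systems. \emph{Manuscripta Math.} \textbf{5} (1971), 299--308.

\end{thebibliography}

\end{document}
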